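\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\e{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\integer{{\mathbb Z}}
\def\real{{\mathbb R}}
\def\torus{{\mathbb T}}

\begin{document}

\title{The critical exponent for the breakdown of invariant tori in dissipative systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the quasi-periodic attractors of the dissipative standard map disappear. Computations of Calleja and Figueras indicate that the tangent and stable bundles of the attractor collide, and that the angle between them vanishes with exponent one.

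We prove that the distance to breakdown, in any $C^r$ norm with $r\ge3$, is the minimal angle raised to the power $1+o(1)$. This holds for every Jacobian in $(0,1)$, every irrational frequency and every $C^3$ potential. In particular, an invariant graph that survives all $C^\infty$ small perturbations is normally hyperbolic and as smooth as the map. For almost every potential, the exponent is also one when only the amplitude is varied, and the amplitudes with a non-smooth circle form a set of dimension zero. Part of the result extends to tori of any dimension.

The proof uses neither a small parameter nor renormalization. We show that the graph depends on the map in an almost Lipschitz way, even at breakdown, and that a near collision of the bundles can be detected on a short piece of orbit. A small bump in the potential then creates conjugate points.
\end{abstract}

\maketitle

\section{Introduction}

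A mechanical system with friction and forcing can have quasi-periodic attractors. The spin-orbit problem with tides is the classical example, and the dissipative standard map is its simplest model. The birth of these attractors is well understood. Once a Diophantine frequency is fixed and a drift parameter is adjusted, the KAM theory of \cite{CCL13} constructs them uniformly in the dissipation. They have asymptotic expansions in the perturbative parameter \cite{CCL17}, and Bustamante and de la Llave \cite{BL22} proved that these expansions are Gevrey.

This paper concerns the other end of the range of the parameter, where the attractor ceases to exist. Two questions arise there. The first is whether KAM theory sees everything: can a rough invariant circle persist in an open set of maps, after the smooth one has gone? The second is how fast the attractor degenerates as the threshold is approached.

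Most of what is known comes from computation. Thresholds were computed in \cite{CC10}. Calleja and Figueras \cite{CF12} observed that the tangent and stable bundles collide at the threshold, and that their minimal angle is asymptotically linear in the parameter. Haro and de la Llave had found the same scenario in skew products \cite{HL06}, where the linear law has since been proved for particular models \cite{BS08,Tim17}.

For autonomous maps, \cite{YL21} explains why the breakdown has to involve a collision. Kong, Massetti and Wang \cite{KMW26} showed that a $C^1$ invariant graph with irrational rotation number is as smooth as the map, and that graphs which are not $C^1$ occur for every Jacobian and every irrational frequency. Zhang and Zhou \cite{ZZ26} give variational bounds for the threshold. Renormalization predicts the structure of the critical circle \cite{ORSS83}, and has been justified for the golden mean and maps close to one-dimensional ones \cite{GY20}. On the first question, Ma\~n\'e \cite{Man78} proved that persistent $C^1$ manifolds are normally hyperbolic, using perturbations that are small only in $C^1$. As far as we know, neither question has been answered for a general Jacobian.

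We answer the first question, and we determine the exponent in the second. See Theorem~\ref{main}. The dissipation may be arbitrarily weak, and there is no arithmetic condition on the frequency.

The difficulty is that a perturbation acts in two ways. It changes the linearized equation, and it moves the orbits along which that equation is evaluated. For a linear cocycle over a fixed rotation the second effect is absent. Here it has to be estimated precisely when normal hyperbolicity is being lost. We show that it costs only a factor $t^{-o(1)}$, where $t$ is the size of the angle. The main reason is that the derivatives of the iterates grow subexponentially, uniformly on the circle, whether or not the circle is smooth. A bump of width $t^\kappa$ makes the first effect dominate the second, and it is small in $C^r$ if $\kappa$ is small.

The destruction of invariant circles by bumps goes back to Herman and Mather \cite{Her83,Mat88}, and the use of conjugate points as an obstruction to \cite{MP85}. Perturbations of the second variation that are small in $C^2$ appear in \cite{CI99}. Our estimate of probabilities is in the spirit of Wegner's estimate \cite{Weg81}.

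\subsection{A preview of the main result}

Consider the map of $\torus\times\real$
\begin{equation}\label{dsm}
 f(x,y)=\bigl(x+\lambda y+\mu-\e V'(x),\ \lambda y+\mu-\e V'(x)\bigr),\qquad 0<\lambda<1,
\end{equation}
with $V$ smooth and not constant. Fix an irrational $\omega$. For small $\e$ there is a unique drift $\mu$ for which \eqref{dsm} has a smooth attracting invariant graph of rotation number $\omega$. Let $\e_c$ be the first positive amplitude at which this fails, and let $\Theta(\e)$ be the minimal angle between the tangent and stable bundles. We show that, for every $V$,
\[
 \Theta(\e)\le(\e_c-\e)^{1-o(1)}\qquad\text{as }\e\uparrow\e_c,
\]
and that a perturbation of $C^r$ size $\Theta(\e)^{1-o(1)}$ destroys the circle. For almost every $V$,
\[
 \lim_{\e\uparrow\e_c}\frac{\log\Theta(\e)}{\log(\e_c-\e)}=1 .
\]
The Jacobian may also depend on $\e$, as in the law $\lambda(\e)=1-\e^\alpha$ of \cite{BL22}.

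\subsection{Organization of the paper}

Section~\ref{prelim} contains the definitions and the basic facts on invariant graphs. In Section~\ref{statements} we state Theorems~\ref{main} and~\ref{higher}, together with Lemma~\ref{mainlemma}, from which both follow. Section~\ref{estimates} estimates the motion of the graph under perturbations. Lemma~\ref{mainlemma} is proved in Section~\ref{windows}, and the theorems in Section~\ref{proofs}. The hypotheses of the lemma are verified in the Appendix.

\section{Preliminaries}\label{prelim}

The facts in this section are essentially known. We prove them in the form in which we will use them.

\subsection{Maps and norms}

Let $\torus^d=\real^d/\integer^d$. A \emph{parameter} is a triple $P=(\lambda,\mu,V)\in(0,1)\times\real^d\times C^3(\torus^d)$. It defines the conformally symplectic map
\[
 f(x,y)=(x+y',y'),\qquad y'=\lambda y+\mu-\nabla V(x).
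\]
We write $|\tilde P-P|_r=|\tilde\lambda-\lambda|+|\tilde\mu-\mu|+\|\tilde V-V\|_{C^r}$. Neighborhoods refer to $|\cdot|_3$. A tilde or a star on an object indicates the parameter to which it belongs.

A lifted orbit $z_n=(x_n,y_n)$ has $y_n=x_n-x_{n-1}$ and
\begin{equation}\label{rec}
 x_{n+1}+\lambda x_{n-1}=F(x_n),\qquad F(x)=(1+\lambda)x+\mu-\nabla V(x).
\end{equation}
The matrix $B=DF=(1+\lambda)\Id-D^2V$ is symmetric, periodic and Lipschitz. An orbit of another parameter $\tilde P$ solves \eqref{rec} with the error
\begin{equation}\label{defect}
 \tilde x_{n+1}+\lambda\tilde x_{n-1}-F(\tilde x_n)
 =\tilde\mu-\mu-\nabla(\tilde V-V)(\tilde x_n)+(\tilde\lambda-\lambda)(\tilde x_n-\tilde x_{n-1}).
\end{equation}
The letters $C,c$ denote positive constants which are locally uniform in $P$.

\subsection{Invariant graphs}

\begin{definition}
An \emph{invariant graph} is a set $\Gamma=\{y=\bar y+\nabla u(x)\}$, with $\bar y\in\real^d$ and $u\in C^1(\torus^d)$, such that $f(\Gamma)=\Gamma$. We denote by $g$ the induced homeomorphism $x_n\mapsto x_{n+1}$, both on $\real^d$ and on $\torus^d$.
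\end{definition}

When $d=1$, the graph of any continuous function has this form.

\begin{lemma}\label{graphs}
Let $\Gamma$ be an invariant graph of $P$.
\begin{itemize}
\item[(a)] We have $g+\lambda g^{-1}=F$. The maps $g^{\pm1}$ are gradients of convex functions. They are Lipschitz, with constants depending only on $\lambda$ and $\|V\|_{C^2}$.
\item[(b)] We have $\mu=(1-\lambda)\bar y$. After adding a constant to $u$,
\begin{equation}\label{action}
 u(x_0)=\min\sum_{j\ge0}\lambda^jL(x_{-j},x_{-j}-x_{-j-1}),\qquad L(x,y)=\tfrac12|y-\bar y|^2-V(x-y).
\end{equation}
The minimum is over the sequences with bounded increments ending at $x_0$, and the orbit in $\Gamma$ attains it.
\end{itemize}
In particular $\Gamma$ is unique, the set of parameters with an invariant graph is closed, and $g$ depends continuously on $P$ in this set.
\end{lemma}

Part (a) is Herman's argument \cite{Her83}. For (b), compare \cite{MS17,ZZ26}.

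\begin{proof}
Invariance gives
\[
 g(x)=x+\lambda(\bar y+\nabla u(x))+\mu-\nabla V(x),\qquad g^{-1}(x)=x-\bar y-\nabla u(x),
\]
so $g+\lambda g^{-1}=F$. Each of these maps is a bijection $\nabla\varphi$ with $\varphi$ superlinear. For every $x$, the function $\varphi-\langle\nabla\varphi(x),\cdot\rangle$ has a minimum, and $x$ is its only critical point. Hence $\varphi$ is convex. The distributions $Dg$ and $\lambda Dg^{-1}$ are therefore nonnegative, and their sum is $B$. So they are bounded.

For fixed $x'$, the function
\[
 x\longmapsto\lambda u(x)-V(x)+\tfrac12|x'-x-\bar y|^2+\langle\mu-(1-\lambda)\bar y,x\rangle
\]
has gradient $g(x)-x'$, so it is minimal at $g^{-1}(x')$. The minimal value, as a function of $x'$, has gradient $\nabla u(x')$. It is therefore periodic, which forces $\mu=(1-\lambda)\bar y$, and it equals $u(x')$ after we add a suitable constant to $u$. Iterating this identity gives \eqref{action}. The last assertions follow from \eqref{action} and the Arzel\`a--Ascoli theorem.
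\end{proof}

\subsection{The linearized equation and the angle}

The linearization of \eqref{rec} is $\xi_{n+1}+\lambda\xi_{n-1}=B(x_n)\xi_n$. In the coordinates $(\xi_{n-1},\xi_n)$, the derivative $Df(z_n)$ is
\[
 T_n=T(B(x_n)),\qquad T(B)=\begin{pmatrix}0&\Id\\-\lambda\Id&B\end{pmatrix}.
\]
A product $S$ of $n$ such matrices, with symmetric $B$'s, is conformally symplectic with factor $\lambda^n$. Its singular values $s_1\ge\dots\ge s_{2d}$ therefore satisfy
\begin{equation}\label{pairing}
 s_k\,s_{2d+1-k}=\lambda^n,\qquad\text{and in particular}\qquad\|S^{-1}\|=\lambda^{-n}\|S\|.
\end{equation}
The substitution $\xi_n=\lambda^{n/2}v_n$ gives the self-adjoint equation
\begin{equation}\label{jacobi}
 (H_xv)_n:=B(x_n)v_n-\sqrt\lambda\,(v_{n+1}+v_{n-1})=0,\qquad x_n=g^n(x).
\end{equation}
Let $Q_x(v)=\langle H_xv,v\rangle$ for $v\in\ell^2(\integer,\real^d)$.

This form is nonnegative. Indeed, for almost every $x$ all the matrices $S_n=Dg(x_n)$ exist and are positive definite, and $S_n+\lambda S_{n-1}^{-1}=B(x_n)$. Hence
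\[
 Q_x(v)=\sum_n\bigl|S_n^{1/2}v_n-\sqrt\lambda\,S_n^{-1/2}v_{n+1}\bigr|^2\ge0,
\]
and the inequality extends to all $x$ by continuity.

\begin{definition}
The \emph{angle} of the invariant graph of $P$ is
\[
 \Theta(P)=\inf\{Q_x(v):x\in\torus^d,\ v\text{ finitely supported},\ |v_0|=1\}\ge0 .
\]
The graph, or the parameter, is \emph{critical} if $\Theta(P)=0$.
\end{definition}

The name is justified in Remark~\ref{angle}. Shifting the index, we see that
\begin{equation}\label{supnorm}
 Q_x(v)\ge\Theta(P)\max_n|v_n|^2 .
\end{equation}

\subsection{Normal hyperbolicity}

We will use the following hypothesis on an invariant graph.

\smallskip\noindent
\textbf{HLE}\quad \emph{The map $g$ is uniquely ergodic, and the Lyapunov exponents of $Df$ on $\Gamma$ are $0$ and $\log\lambda$, each of multiplicity $d$.}
\smallskip

We quote two results. The first is Furman's theorem \cite{Fur97}: if a continuous linear cocycle over a uniquely ergodic homeomorphism of a compact metric space has top exponent $\chi$, then for every $\eta>0$ its $n$-th iterate has norm at most $C_\eta e^{(\chi+\eta)n}$ at every point.

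The second is \cite[Theorem 4.1]{HPS77}. Suppose that $\Gamma$ is $C^1$ and that $T\Gamma$ has a continuous invariant complement $E^s$ such that, for all $\eta>0$ and $n\ge0$,
\begin{equation}\label{NH}
 \|Df^n|_{E^s}\|\le C_\eta\lambda^ne^{\eta n},\qquad\|Df^{\pm n}|_{T\Gamma}\|\le C_\eta e^{\eta n}.
\end{equation}
Then $\Gamma$ is a normally hyperbolic attractor, it is as smooth as $f$, and it persists under $C^1$ small perturbations of $f$.

\begin{lemma}\label{smooth}
Assume \textbf{\emph{HLE}}. Then $\Theta(P)>0$ if and only if $\Gamma$ is $C^1$, and in that case \eqref{NH} holds.
\end{lemma}

The first part of the proof is the relation between spectral gap and hyperbolicity of \cite{AMB92}.

\begin{proof}
Suppose $\Theta>0$. Take functions $\phi_k$ on $\integer$, each supported on at most $N$ sites, with $\sum_k\phi_k^2=1$ and $\sum_k|\phi_k(n+1)-\phi_k(n)|^2\le CN^{-2}$. Expanding the forms and using \eqref{supnorm},
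\[
 Q_x(v)\ge\sum_kQ_x(\phi_kv)-CN^{-2}\|v\|^2\ge(\Theta N^{-1}-CN^{-2})\|v\|^2 .
\]
Thus $Q_x(v)\ge\gamma\|v\|^2$ for some $\gamma>0$.

It follows that each $v_0$ extends to a unique solution of \eqref{jacobi} which is square summable at $+\infty$. For this solution,
\begin{equation}\label{tail}
 \gamma\sum_{j\ge k}|v_j|^2\le Q_x(v\mathbf 1_{[k,\infty)})=\sqrt\lambda\,\langle v_{k-1},v_k\rangle .
\end{equation}
Hence $\sum_{j\ge k}|v_j|^2\le\gamma^{-2}|v_{k-1}|^2$, and $v$ decays exponentially, uniformly in $x$. These solutions form an invariant bundle $E^s$ of rank $d$. It is closed, hence continuous. The solutions decaying at $-\infty$ form a bundle $E^c$ in the same way, and $E^s\cap E^c=0$ since $H_x$ is injective on $\ell^2$.

The exponents of $Df$ are smaller than $\frac12\log\lambda$ on $E^s$ and larger on $E^c$. By \textbf{HLE} they are $\log\lambda$ and $0$ respectively. Furman's theorem gives \eqref{NH} with $E^c$ in place of $T\Gamma$.

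Consider a point $z=(x,y)$ such that $\Gamma$ is differentiable along its orbit. All the singular values of $Df^{-n}$ are at least $ce^{-\eta n}$. If $T_z\Gamma\ne E^c$, some tangent vector grows at least like $\lambda^{-n}e^{-\eta n}$ under $Df^{-n}$, so that $\det Dg^{-n}(x)\to\infty$. Since $\int\det Dg^{-n}=1$, Fatou's lemma shows that this happens only on a null set. Thus the Lipschitz graph $\Gamma$ is almost everywhere tangent to a continuous bundle, and it is $C^1$.

Conversely, suppose that $\Gamma$ is $C^1$. Then $\frac1n\log\det Dg^n$ converges uniformly to a constant, which is $0$ because $\int\det Dg^n=1$. By \textbf{HLE}, all the exponents on $T\Gamma$ are $0$ and all those on the quotient bundle are $\log\lambda$. These rates are uniform, by Furman's theorem. A solution with $|\xi_n|\le C\lambda^{n/2}$ for all $n\in\integer$ must be tangent to $\Gamma$, as one sees by letting $n\to-\infty$, and must then vanish, as one sees by letting $n\to+\infty$. So \eqref{jacobi} has no bounded nonzero solution.

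If $\Theta$ were zero, there would be $x$ and $v$ with $|v_0|=\max|v_n|=1$ and $Q_x(v)$ arbitrarily small. Since $0\le H_x\le C$, we have $\|H_xv\|^2\le CQ_x(v)$. A pointwise limit would be a bounded nonzero solution.
\end{proof}

\begin{remark}\label{angle}
When $\Theta>0$, the bundles are given by $v_1=m^sv_0$ and $v_1=m^cv_0$. The matrices are symmetric, because the Wronskian of two decaying solutions vanishes. For fixed $v_0$, the form $Q_x$ is minimized by gluing the two decaying solutions, and the minimum is $\sqrt\lambda\langle(m^c-m^s)v_0,v_0\rangle$. With \eqref{tail}, this gives $0\le m^s\le m^c=\lambda^{-1/2}Dg$. The slopes are thus bounded, and $\Theta$ is comparable to the smallest Euclidean angle between $E^s$ and $T\Gamma$, with constants that stay bounded at breakdown.
\end{remark}

\subsection{The drift}

Let $d=1$ and let $\omega$ be irrational. We denote by $\G_\omega$ the set of pairs $p=(\lambda,V)$ such that, for some $\mu$, the parameter $(\lambda,\mu,V)$ has an invariant graph on which $g:\real\to\real$ has rotation number $\omega$. The complement of $\G_\omega$ is denoted by $\D_\omega$. For pairs, $|\tilde p-p|_r=|\tilde\lambda-\lambda|+\|\tilde V-V\|_{C^r}$, and $\dist_r$ is the corresponding distance.

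\begin{lemma}\label{drift}
The set $\G_\omega$ is closed. The drifts of $p,\tilde p\in\G_\omega$ satisfy
\[
 |\tilde\mu-\mu|\le(1+|\omega|)\,|\tilde p-p|_1 .
\]
If the graph of $p$ satisfies \eqref{NH}, then $p$ is an interior point of $\G_\omega$.
\end{lemma}

In particular the drift is unique, and we may write $\Theta(p)$.

\begin{proof}
Take any two parameters with invariant graphs, and let $\Delta(x)$ be the right side of \eqref{defect} for $\tilde x_n=x$ and $\tilde x_{n-1}=\tilde g^{-1}(x)$. Then
\[
 g-\tilde g=\lambda(\tilde g^{-1}-g^{-1})-\Delta .
\]
The integrals over a period of $(g-\tilde g)_+$ and $(\tilde g^{-1}-g^{-1})_+$ are equal, since they measure the same area. If $\Delta>0$ everywhere, the first is at most $\lambda$ times the second. Then both vanish, and $\tilde g-g\ge\Delta>0$. If one of the rotation numbers is irrational, this implies that the one of $\tilde g$ is strictly larger \cite[Section 11.1]{KH95}. The case $\Delta<0$ is symmetric.

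Consequently, if both rotation numbers are $\omega$, then $\Delta$ has a zero. Since $|x-\tilde g^{-1}(x)-\omega|\le1$, this gives the estimate. Closedness follows from it and Lemma~\ref{graphs}.

Under \eqref{NH} the graph persists for all nearby parameters. For small $\delta>0$, the rotation numbers at $(\lambda,\mu\pm\delta,V)$ lie strictly on opposite sides of $\omega$. This remains true for pairs close to $p$, and the intermediate value theorem provides a drift.
\end{proof}

\subsection{Almost every potential}

Fix an integer $q\ge d+4$ and let
\[
 W(x)=\sum_k|k|^{-q}\bigl(a_k\cos2\pi k\cdot x+b_k\sin2\pi k\cdot x\bigr),
\]
where $k$ runs over $(\integer^d\setminus0)/\pm$ and the $a_k,b_k$ are independent standard Gaussian variables. Almost surely $W\in C^{q-d-1}$. We say that a property holds for \emph{almost every} $V$ if, for every such $q$ and every $V_0\in C^3$, it holds almost surely for $V=V_0+W$. Such a property is prevalent, in the sense of \cite{HSY92}, in each $C^r$ with $3\le r<\infty$.

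\section{Statement of the main result, Theorem~\ref{main}}\label{statements}

\subsection{Main Theorem}

\begin{theorem}[Main Theorem]\label{main}
Let $d=1$ and let $\omega$ be any irrational number.
\begin{itemize}
\item[(A)] For $p=(\lambda,V)\in\G_\omega$, with invariant graph $\Gamma$, the following are equivalent:
\begin{itemize}
\item[(i)] $\Theta(p)>0$;
\item[(ii)] $\Gamma$ is $C^1$;
\item[(iii)] $\Gamma$ is a normally hyperbolic attractor, as smooth as the map;
\item[(iv)] $p$ is an interior point of $\G_\omega$;
\item[(v)] $(\lambda,V+\Psi)\in\G_\omega$ for all $\Psi$ in some neighborhood of $0$ in $C^\infty(\torus)$.
\end{itemize}
\item[(B)] Let $p_*\in\G_\omega$ be critical, let $r\ge3$ be an integer and let $0<\kappa<1$. For all $p\in\G_\omega$ close enough to $p_*$,
\begin{equation}\label{law}
 \Theta(p)^{1+\kappa}\le\dist_r(p,\D_\omega)\le\Theta(p)^{1-\kappa}.
\end{equation}
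\item[(C)] Let $J\subset(0,\infty)$ be a compact interval and let $\lambda:J\to(0,1)$ be Lipschitz. Put $p_\e=(\lambda(\e),\e V)$, and let $J_s$ and $J_c$ be the sets of $\e\in J$ for which $p_\e\in\G_\omega$ with $\Theta>0$ and $\Theta=0$ respectively. Consider
\begin{equation}\label{ratio}
 \frac{\log\Theta(p_\e)}{\log\dist(\e,J_c)}\qquad\text{for }\e\in J_s,\quad\dist(\e,J_c)\to0 .
\end{equation}
For every $V\in C^3$ the lower limit of \eqref{ratio} is at least $1$. For almost every $V$ the limit is $1$, and $J_c$ has upper box dimension zero.
\end{itemize}
\end{theorem}

\begin{remark}
The new implication in (A) is $(v)\Rightarrow(i)$. That a $C^1$ graph is smooth and persistent was proved in \cite{KMW26}. By (A), the critical pairs are exactly the boundary of the open set $\D_\omega$, so they are nowhere dense, also in the $C^\infty$ topology. If $V\in C^\infty$ and $\omega$ is Diophantine, then (iii) and \cite{Yoc84} give a $C^\infty$ embedding $K$ with $f\circ K(\theta)=K(\theta+\omega)$. Thus every robust invariant graph of Diophantine frequency is a KAM torus.
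\end{remark}

\begin{remark}
Theorem~\ref{main} identifies the exponent found in \cite{CF12}. We do not prove that $\Theta(p_\e)/\dist(\e,J_c)$ has a limit. For one prescribed potential, such as the cosine, we obtain \eqref{law} and one inequality in \eqref{ratio}; the other requires a transversality that we establish only for almost every $V$. Our perturbations are not small in an analytic norm, and our constants are not uniform as $\lambda\to1$.
\end{remark}

\subsection{Tori of higher dimension}

We call an invariant graph \emph{H\"older quasi-periodic} if $g$ is conjugate to a minimal translation of $\torus^d$ by a homeomorphism which, together with its inverse, is H\"older for some positive exponent.

\begin{theorem}\label{higher}
Let $d\ge1$.
\begin{itemize}
\item[(A)] A H\"older quasi-periodic graph of class $C^1$ is a normally hyperbolic attractor, as smooth as the map.
\item[(B)] Suppose that $P_*$ has a H\"older quasi-periodic graph which is not $C^1$. Then every neighborhood of $0$ in $C^\infty(\torus^d)$ contains a $\Psi$ such that $(\lambda_*,\mu_*,V_*+\Psi)$ has no invariant graph. Moreover, for $0<\kappa<1$, every $P$ close enough to $P_*$ which has an invariant graph satisfies $\Theta(P)\le|P-P_*|_2^{1-\kappa}$.
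\item[(C)] Given $\lambda$ and $\mu$, for almost every $V$ any H\"older quasi-periodic graph of $(\lambda,\mu,V)$ is $C^1$.
\end{itemize}
\end{theorem}

\subsection{Main Lemma}

The lemma involves the pieces of orbit on which a near collision takes place, and a finite family of perturbations.

\begin{definition}\label{window}
Let $0<t<1$. A \emph{$t$-window} of length $N\ge1$ consists of an orbit segment $x_0,\dots,x_{N+1}$ of $g$, a number $0\le E\le t$, and vectors $v_0,\dots,v_{N+1}\in\real^d$ such that $\max|v_j|=1$, $|v_0|<t$, $|v_{N+1}|<t$, and
\[
 |v_j|\ge t,\qquad\sqrt\lambda\,(v_{j+1}+v_{j-1})=(B(x_j)-E)v_j\qquad\text{for }1\le j\le N.
\]
\end{definition}

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Let $1/w>6$ be an integer. Let $\psi_w$ be the periodic function of zero average with
\[
 \psi_w''(x)=\chi(x/w)-w\textstyle\int\chi\qquad\text{for }|x|\le\frac12 .
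\]
We denote by $\B_w$ the set of the $w^{-d}$ functions $\Psi(x)=\sum_{i=1}^d\psi_w(x^i-\bar x^i)$, where $\bar x\in(w\integer/\integer)^d$. They satisfy
\begin{gather}
 \|\Psi\|_{C^1}\le Cw,\qquad\|\Psi\|_{C^r}\le C_rw^{2-r}\quad(r\ge2),\label{bumpnorm}\\
 D^2\Psi\ge-6w\Id\ \text{ everywhere},\qquad D^2\Psi(x)\ge(1-6w)\Id\ \text{ if }\max_i|x^i-\bar x^i|\le2w.\label{bumphess}
\end{gather}

\begin{lemma}[Main Lemma]\label{mainlemma}
Let $\F$ be a set of parameters with invariant graphs. Assume that $P_*\in\F$ satisfies \textbf{\emph{HLE}}, and that the following holds.
\begin{itemize}
\item[\textbf{\emph{HSW}}] For every $\kappa>0$, if $P\in\F$ is close enough to $P_*$ and $t<t_0(\kappa)$, then every $t$-window of $P$ satisfies
\[
 N\le t^{-\kappa},\qquad\|T_j\cdots T_{i+1}\|\le t^{-\kappa}\quad(0\le i\le j\le N).
\]
\end{itemize}
Let $0<\kappa<\frac14$ and $C_0>0$. There are a neighborhood $U$ of $P_*$ and $t_1>0$ such that the following hold whenever $P\in\F\cap U$ and $\Theta(P)<t<t_1$.
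\begin{itemize}
\item[(A)] If $\tilde P$ has an invariant graph and $|\tilde P-P|_2\le t$, then $\Theta(\tilde P)\le t^{1-\kappa}$.
\item[(B)] Let $w=1/\lceil t^{-\kappa}\rceil$. There is $\Psi\in\B_w$ such that, for all $s\in[t^{1-\kappa},t^\kappa]$, no parameter $\tilde P$ with
\[
 |\tilde\lambda-\lambda|+\|\tilde V-V-s\Psi\|_{C^2}\le t,\qquad|\tilde\mu-\mu|\le C_0sw
\]
has an invariant graph.
\end{itemize}
\end{lemma}

\section{Estimates near an invariant graph}\label{estimates}

In this section and the next, $P_*$ is a fixed parameter satisfying \textbf{HLE}. Its graph may be critical.

\subsection{Growth of the linearized equation}

Given $\rho>0$, we call $\lambda$ and a sequence of symmetric matrices $B_j$ \emph{$\rho$-admissible} if $|\lambda-\lambda_*|\le\rho$ and there are points $x_j$ with $|x_{j+1}-g_*(x_j)|\le\rho$ and $\|B_j-B_*(x_j)\|\le\rho$.

\begin{lemma}\label{slow}
For every $\eta>0$ there are $\rho$ and $C_\eta$ such that, for $\rho$-admissible sequences, $S=T(B_n)\cdots T(B_1)$ satisfies
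\[
 \|S\|\le C_\eta e^{\eta n},\qquad\|S^{-1}\|\le C_\eta\lambda^{-n}e^{\eta n}.
\]
\end{lemma}

\begin{proof}
By Furman's theorem there is $n_0$ such that the products of length $n_0$ along the orbits of $g_*$ have norm at most $e^{\eta n_0/2}$. By continuity, admissible products of that length have norm at most $e^{\eta n_0}$ if $\rho$ is small. Cut $S$ into such blocks, and use \eqref{pairing} for the inverse.
\end{proof}

By Lemma~\ref{graphs}, if $P$ is close to $P_*$ and has an invariant graph, the matrices $B(x_j)$ along the orbits of $g$ are $\rho/2$-admissible.

\subsection{A non-linear estimate}

\begin{lemma}\label{shadow}
Let $x_j$ be an orbit of $P$ with $\|T_j\cdots T_{i+1}\|\le A$ for $0\le i\le j\le N$, where $N\le A$. Let $x_j'$ solve \eqref{rec}, for $1\le j\le N$, with errors at most $h$. Put $D_j=(x_j'-x_j,x'_{j+1}-x_{j+1})$. If $|D_0|\le h\le cA^{-4}$, then $|D_j|\le3A^2h$ for $0\le j\le N$. If the errors vanish, then also
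\[
 |D_N-T_N\cdots T_1D_0|\le CA^6h^2 .
\]
\end{lemma}

\begin{proof}
We have $D_j=T_jD_{j-1}+R_j$ with $|R_j|\le h+C|D_{j-1}|^2$. If the bound holds up to $j-1$, then $|R_i|\le h+9CA^4h^2\le2h$ for $i\le j$, and so $|D_j|\le Ah+2NAh\le3A^2h$. When the errors vanish, $|R_i|\le9CA^4h^2$, which gives the last estimate.
\end{proof}

\subsection{Dependence of the graph on the map}

The next estimate replaces normal hyperbolicity.

\begin{proposition}\label{holder}
For every $\kappa>0$ there are a neighborhood $U$ of $P_*$ and $\sigma_0>0$ with the following property. If $P\in U$ and $\tilde P$ have invariant graphs, $|\tilde P-P|_2\le1$ and $|\tilde P-P|_1\le\sigma\le\sigma_0$, then
\[
 \|\tilde g-g\|_{C^0}\le\sigma^{1-\kappa}.
\]
\end{proposition}

\begin{proof}
Let $\hat u=\tilde u-u$ and $\delta=\|\nabla\hat u\|_{C^0}$. By Lemma~\ref{graphs}, both graphs lie in a fixed compact set, $\nabla\hat u$ has a bounded Lipschitz constant, and $\|\tilde g-g\|_{C^0}\le C(\delta+\sigma)$.

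Choose $\tilde x_0$ with $|\nabla\hat u(\tilde x_0)|=\delta$, and let $x_0=\tilde x_0+c\nabla\hat u(\tilde x_0)$. If $c$ is small, then $\hat u(x_0)-\hat u(\tilde x_0)\ge c\delta^2/2$. Let $z_j$ be the orbit in $\Gamma$ over $x_0$, and $\tilde z_j$ the orbit in $\tilde\Gamma$ over $\tilde x_0$. We use each as a competitor in the problem \eqref{action} of the other parameter. With $\Lambda_j=\tilde\lambda^j\tilde L-\lambda^jL$, this gives
\[
 \hat u(x_0)\le\sum_{j\ge0}\Lambda_j(z_{-j}),\qquad\hat u(\tilde x_0)\ge\sum_{j\ge0}\Lambda_j(\tilde z_{-j}).
\]
On bounded sets of $\torus^d\times\real^d$, the Lipschitz constant of $\Lambda_j$ is at most $C\sigma(1+j)(\lambda+\sigma)^j$. Therefore
\begin{equation}\label{key}
 \delta^2\le C\sigma\sum_{j\ge0}(1+j)(\lambda+\sigma)^j\dist(z_{-j},\tilde z_{-j}).
\end{equation}
The distances are taken in $\torus^d\times\real^d$, so they are bounded.

Fix $\eta>0$. We claim that, if $U$ is small,
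\begin{equation}\label{backward}
 \dist(z_{-j},\tilde z_{-j})\le C_\eta\lambda^{-j}e^{2\eta j}(\delta+\sigma)\qquad\text{for all }j\ge0 .
\end{equation}
By \eqref{defect}, the differences $d_i=\tilde x_i-x_i$ satisfy
\[
 d_{i+1}+\lambda d_{i-1}=B_id_i+O(\sigma),\qquad|d_0|+|d_1|\le C(\delta+\sigma),
\]
where $B_i$ is the average of $B$ on the segment $[x_i,\tilde x_i]$. As long as $|d_i|\le c\rho$, the matrices $B_i$ are $\rho$-admissible. Solving backwards with Lemma~\ref{slow}, we obtain \eqref{backward} by induction until its right side exceeds a fixed multiple of $\rho$. The right side increases with $j$ and the left side is bounded. So \eqref{backward} also holds from then on, after enlarging $C_\eta$.

Let $n$ be the first integer with $\lambda^n\le\sigma^4$. For small $\sigma$, the terms $j>n$ of the sum in \eqref{key} add up to at most $C\lambda^{n/2}\le C\sigma^2$. For $j\le n$ we use \eqref{backward} and $(1+\sigma/\lambda)^j\le2$. We get
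\[
 \delta^2\le C_\eta\,\sigma\,e^{3\eta n}(\delta+\sigma),\qquad\text{hence}\qquad\delta\le C_\eta\,\sigma e^{3\eta n}\le C_\eta\,\sigma^{1-C\eta}.
\]
It remains to take $\eta$ small, and then $\sigma_0$ small.
\end{proof}

\section{Windows and the proof of the Main Lemma}\label{windows}

\subsection{Existence and properties of windows}

\begin{lemma}\label{exists}
If $\Theta(P)<t<1$, then $P$ has a $t$-window. For any $t$-window, $v^\circ=v\mathbf 1_{[1,N]}$ satisfies $Q_{x_0}(v^\circ)\le3Nt$.
\end{lemma}

\begin{proof}
There is a finitely supported vector of norm at least $1$ on which some $Q_x$ is smaller than $t$. So the restriction of $Q_x$ to a finite interval has an eigenvalue $0\le E<t$. Extend the eigenvector by zero and normalize it by $\max|v_j|=1$. The maximal interval around a point of maximum on which $|v_j|\ge t$ gives a window. Finally,
\[
 Q_{x_0}(v^\circ)=E\sum_{j=1}^N|v_j|^2+\sqrt\lambda\,\bigl(\langle v_0,v_1\rangle+\langle v_N,v_{N+1}\rangle\bigr)\le Nt+2t.\qedhere
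\]
\end{proof}

Inside a window, $\xi_j=\lambda^{j/2}v_j$ decays at the rate $\sqrt\lambda$, which lies between the two rates in \textbf{HLE}. The next lemma shows that this forces an extra direction to contract. It is used in the Appendix to verify \textbf{HSW}.

\begin{lemma}\label{flat}
Let $0<\kappa<\frac1{10}$, $A=t^{-\kappa}$, $m=\lceil4\log t/\log\lambda\rceil$ and $\ell=2m$. If $P$ is close enough to $P_*$ and $t<t_0(\kappa)$, then $\ell\le A$ and the following holds. Take a $t$-window of $P$, points $x_j'$ with $|x_j'-x_j|\le t$, and $T_j'=T(B(x_j'))$ for $1\le j\le N$. Any product of at most $\ell$ consecutive $T_j'$ has norm at most $A$, and any product of exactly $\ell$ consecutive $T'_j$ has $s_d\le t^{1/2}$.
\end{lemma}

\begin{proof}
Since $\ell\le C\log(1/t)$, Lemma~\ref{slow} with $\eta$ small gives the bound $A$ for the products of at most $\ell$ factors. This applies both to the $T_j'$ and to $T_j^E=T(B(x_j)-E)$.

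Consider a block of $\ell$ indices in $[1,N]$, and relabel it $1,\dots,\ell$. Put $S=T^E_\ell\cdots T^E_1=S''S'$, where $S'$ and $S''$ have $m$ factors each. The vectors $\zeta_j=\lambda^{j/2}(v_j,\sqrt\lambda\,v_{j+1})$ satisfy
\[
 \zeta_j=T_j^E\zeta_{j-1},\qquad ct\lambda^{j/2}\le|\zeta_j|\le2\lambda^{j/2}.
\]
Let $s=s_d(S)$, so that $s_{d+1}(S)=\lambda^{2m}/s$. Split $\zeta_0=\zeta^++\zeta^-$ along the first $d$ and the last $d$ right singular vectors of $S$. Then $|\zeta^+|\le|\zeta_{2m}|/s\le2\lambda^m/s$ and $|S\zeta^-|\le2\lambda^{2m}/s$. By \eqref{pairing},
\[
 ct\lambda^{m/2}\le|\zeta_m|\le\|S'\|\,|\zeta^+|+\|(S'')^{-1}\|\,|S\zeta^-|\le4A\lambda^m/s .
\]
Since $\lambda^{m/2}\le t^2$, we get $s\le CAt$. Replacing the factors $T_j^E$ by $T_j'$, one at a time, changes the product by at most $C\ell A^2t$. The new product thus has $s_d\le CA^3t\le t^{1/2}$.
\end{proof}

\subsection{Proof of Lemma~\ref{mainlemma}}

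\begin{proof}
Put $A=t^{-\kappa/20}$. By Lemma~\ref{exists} and \textbf{HSW}, $P$ has a $t$-window with $N\le A$ along which all the products have norm at most $A$.

We first transfer this window to a perturbed map. Suppose that $\tilde P$ has an invariant graph and that
\[
 |\tilde P-P|_2\le1,\qquad|\tilde P-P|_1\le\sigma,\qquad t\le\sigma\le A^{-6}.
\]
Proposition~\ref{holder} gives $\|\tilde g-g\|_{C^0}\le\sigma^{1-\kappa/20}\le A\sigma$. Let $\tilde x_j=\tilde g^j(x_0)$. By \eqref{defect}, Lemma~\ref{shadow} applies with $h=A\sigma$, and
\begin{equation}\label{close}
 |\tilde x_j-x_j|\le3A^3\sigma\qquad(1\le j\le N).
\end{equation}
We evaluate the form of $\tilde P$ along this orbit on the vector $v^\circ$. Its diagonal entries are
\[
 \tilde B(\tilde x_j)=B(x_j)-D^2(\tilde V-V)(\tilde x_j)+O(A^3\sigma),
\]
and the other entries change by $O(\sigma)$. From \eqref{supnorm} and Lemma~\ref{exists} we obtain
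\begin{equation}\label{transfer}
 0\le\Theta(\tilde P)\le CA^4\sigma-\sum_{j=1}^N\bigl\langle D^2(\tilde V-V)(\tilde x_j)v_j,v_j\bigr\rangle .
\end{equation}

For (A), take $\sigma=t$. The right side of \eqref{transfer} is at most $CA^4t\le t^{1-\kappa}$.

For (B), choose $k$ with $|v_k|=1$, and let $\Psi\in\B_w$ have its center $\bar x$ within $w$ of $x_k$ in each coordinate. Suppose that a parameter $\tilde P$ as in (B) has an invariant graph. Since $sw\ge t/2$, \eqref{bumpnorm} allows us to take $\sigma=Csw$. As $s\le t^\kappa=A^{-20}$, \eqref{close} gives $|\tilde x_k-x_k|\le w$. By \eqref{bumphess},
\[
 \sum_{j=1}^N\langle D^2\Psi(\tilde x_j)v_j,v_j\rangle\ge1-6wN\ge\tfrac12 .
\]
Now \eqref{transfer} yields
\[
 0\le CA^4sw+CAt-\tfrac12s\le s\bigl(CA^{-16}+CA^{-19}-\tfrac12\bigr),
\]
which is false for small $t$.
\end{proof}

\section{Proof of the theorems}\label{proofs}

\subsection{An estimate of probabilities}

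Fix $0<\kappa<\frac14$, and put $w=1/\lceil t^{-\kappa}\rceil$ as before. For a closed set $\X\subset C^3(\torus^d)$ we define
\[
 \partial_t\X=\bigcup_{\Psi\in\B_w}\bigl\{V\in\X:\ V+s\Psi\notin\X\ \text{ for all }s\in[t^{1-2\kappa},t^{2\kappa}]\bigr\}.
\]
Each set in the union is a difference of closed sets.

\begin{lemma}\label{wegner}
Let $b=q+d+2$. Then $\operatorname{Prob}(V_0+W\in\partial_t\X)\le Ct^{1-b\kappa}$, where $C$ does not depend on $\X$ or $V_0$.
\end{lemma}

\begin{proof}
Fix $\Psi\in\B_w$. It has zero average, and its norm $M$ in the Cameron--Martin space of $W$ is at most $C\|\Psi\|_{C^q}\le Cw^{-q}$. We can write $W=\tau\Psi+W'$, where $\tau$ is a Gaussian variable of variance $M^{-2}$, independent of $W'$.

Fix $W'$, and let $s_0=t^{1-2\kappa}$ and $s_1=t^{2\kappa}$. If two values of $\tau$ put $V_0+W$ in the set that corresponds to $\Psi$, their difference does not lie in $[s_0,s_1]$. Divide $\real$ into intervals of length $s_1$. In each of them, these values form a set of diameter at most $s_0$. The density of $\tau$ is unimodal and bounded by $M$, so its suprema over the intervals add up to at most $s_1^{-1}+3M$. The conditional probability is thus at most $s_0(s_1^{-1}+3M)$. We conclude by integrating in $W'$ and summing over the $w^{-d}$ functions $\Psi$.
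\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
Let $\F$ be the set of pairs in $\G_\omega$, each with its drift. By Proposition~\ref{circles}, the Main Lemma applies at every point of $\F$. Lemma~\ref{drift} controls the drifts. In part (B) of the Main Lemma it gives $|\tilde\mu-\mu|\le C(sw+t)\le C_0sw$, with $C_0$ depending only on $\omega$.

We therefore have the following for $0<\kappa<\frac14$, for $p=(\lambda,V)\in\G_\omega$ close to a given point of $\G_\omega$, and for $\Theta(p)<t<t_1$:
\begin{itemize}
\item[(a)] if $\tilde p\in\G_\omega$ and $|\tilde p-p|_2\le t$, then $\Theta(\tilde p)\le Ct^{1-\kappa}$;
\item[(b)] there is $\Psi\in\B_w$ such that $\tilde p\in\D_\omega$ whenever $|\tilde p-(\lambda,V+s\Psi)|_2\le t$ for some $s\in[t^{1-\kappa},t^\kappa]$.
\end{itemize}
By a finite covering, $t_1$ can be taken uniform on compact subsets of $\G_\omega$.

\smallskip
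\emph{Part (A).} Lemma~\ref{smooth} shows that (i), (ii) and (iii) are equivalent. They imply (iv) by Lemma~\ref{drift}, and (iv) implies (v). If $\Theta(p)=0$, then (b) holds for all small $t$. With $s=t^{1-\kappa}$, \eqref{bumpnorm} gives
\begin{equation}\label{cost}
 \|s\Psi\|_{C^r}\le C_r\,t^{1-(r-1)\kappa}.
\end{equation}
Given $r$, this tends to zero if $\kappa<1/r$. So (v) fails.

\smallskip
\emph{Part (B).} Applying (a) at $p_*$, we see that $\Theta(p)\to0$ as $p\to p_*$ in $\G_\omega$. Letting $t\downarrow\Theta(p)$ in \eqref{cost} gives
\[
 \delta:=\dist_r(p,\D_\omega)\le C_r\,\Theta(p)^{1-(r-1)\kappa}.
\]
Suppose now that $\Theta(p)>0$, so that $\delta>0$. Take $\tilde p\in\D_\omega$ with $|\tilde p-p|_r\le2\delta$. The segment from $p$ to $\tilde p$ contains a boundary point $p'$ of $\G_\omega$. It is critical by part (A), and it is close to $p_*$ because $r\ge3$. Applying (a) at $p'$ gives $\Theta(p)\le C\delta^{1-\kappa}$. Since $\kappa$ is arbitrary and $\Theta(p)$ is small, these two inequalities prove \eqref{law}.

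\smallskip
\emph{Part (C).} For each $V$, the pairs $p_\e\in\G_\omega$ form a compact set, and $\e\mapsto p_\e$ is Lipschitz. Applying (a) at the closest critical parameter gives $\Theta(p_\e)\le C\dist(\e,J_c)^{1-\kappa}$ when this distance is small. This is the assertion for every $V$.

For the rest, divide $J$ into $2^n$ equal closed intervals $I$, and consider the closed sets
\[
 \X_I=\{V:p_\e\in\G_\omega\text{ for all }\e\in I\},\qquad
 \Y_I=\{V:p_\e\in\G_\omega\text{ for some }\e\in I\}.
\]
Adding $s\Psi$ to $V$ adds $\e s\Psi$ to the potential of $p_\e$. If $s\in[t^{1-2\kappa},t^{2\kappa}]$ and $t$ is small, then $\e s$ lies in the range allowed in (b).

Given $\beta>0$, choose $\kappa$ with $(1+\beta)(1-b\kappa)>1$, and put $t_n=2^{-n(1+\beta)}$. Then $\sum_n2^nt_n^{1-b\kappa}<\infty$. By Lemma~\ref{wegner} and the Borel--Cantelli lemma, almost surely $V\notin\partial_{t_n}\X_I$ for all large $n$ and all $I$. On the other hand, for large $n$, if $V\in\X_I$ and $\Theta(p_\e)<t_n$ for some $\e\in I$, then (b) gives $V\in\partial_{t_n}\X_I$. Thus almost surely, for large $n$,
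\begin{equation}\label{lower}
 V\in\X_I\quad\Longrightarrow\quad\Theta(p_\e)\ge2^{-n(1+\beta)}\ \text{ for all }\e\in I .
\end{equation}
Let $\e\in J_s$ with $\delta=\dist(\e,J_c)$ small. Take $I\ni\e$ with $\delta/4<|I|\le\delta/2$. The interval $I$ misses $J_c$, while $J_s$ and $\{\e:p_\e\in\D_\omega\}$ are open in $J$. Hence $I\subset J_s$, and \eqref{lower} gives $\Theta(p_\e)\ge c\delta^{1+\beta}$. Taking a sequence $\beta\to0$, we conclude that \eqref{ratio} tends to $1$ almost surely.

Finally, put $t_n=2^{-n(1-\kappa)}$. For large $n$ we have $|p_\e-p_{\e'}|_2\le t_n$ for $\e,\e'\in I$. So, by (b), if $I$ meets $J_c$ then $V\in\partial_{t_n}\Y_I$. By Lemma~\ref{wegner}, the expected number of intervals with $V\in\partial_{t_n}\Y_I$ is at most $C2^{(b+1)\kappa n}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely this number is at most $2^{(b+2)\kappa n}$ for large $n$. The upper box dimension of $J_c$ is then at most $(b+2)\kappa$, and we let $\kappa\to0$ along a sequence.
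\end{proof}

\subsection{Proof of Theorem~\ref{higher}}

\begin{proof}
By Proposition~\ref{tori}, a H\"older quasi-periodic graph satisfies \textbf{HLE}, and \textbf{HSW} with $\F=\{P_*\}$. Part (A) follows from Lemma~\ref{smooth}. If the graph is not $C^1$, the same lemma gives $\Theta(P_*)=0$. The Main Lemma then applies for all small $t$, and with \eqref{cost} it proves (B).

For (C), let $\X$ be the closed set of potentials for which $(\lambda,\mu,V)$ has an invariant graph, and fix $\kappa<1/b$. By the Main Lemma, a potential with a H\"older quasi-periodic graph that is not $C^1$ belongs to $\partial_t\X$ for all small $t$. By Lemma~\ref{wegner}, this has probability zero.
\end{proof}

\appendix
\section{Verifying the hypotheses of the Main Lemma}

\subsection{Circles with irrational rotation number}

We use a result of Arnaud and Berger \cite[Key Lemma]{AB16}: if a Jordan curve is invariant under a $C^{1+\alpha}$ diffeomorphism of a surface, then any ergodic hyperbolic probability measure carried by the curve is supported on a periodic orbit.

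\begin{proposition}\label{circles}
Let $d=1$, and let $\F$ be the set of parameters with an invariant graph of irrational rotation number $\omega$. Then \textbf{\emph{HLE}} and \textbf{\emph{HSW}} hold at every $P_*\in\F$.
\end{proposition}

\begin{proof}
A circle homeomorphism with irrational rotation number is uniquely ergodic and has no periodic points. The two exponents add up to $\log\lambda$. They cannot have opposite signs, by \cite{AB16}. They cannot both be negative, since the measure would then be supported on a periodic sink \cite{Kat80}. So they are $0$ and $\log\lambda$.

For \textbf{HSW}, take a $t$-window of some $P\in\F$ close to $P_*$, and let $A$ and $\ell$ be as in Lemma~\ref{flat}. Since $d=1$, each block of $\ell$ factors has norm at most $t^{1/2}<1$. Cutting into blocks, we see that every product along the window has norm at most $A$.

We now show that a long window would produce a periodic point. Let $h=A^{-7}$, $0\le i\le N-\ell$ and $|x'-x_i|\le h$. Lemma~\ref{shadow}, applied to the orbit of $x'$ on a single block, gives
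\[
 |g^\ell(x')-x_{i+\ell}|\le Ct^{1/2}h+CA^6h^2\le h/2 .
\]
If $N\ge3\ell/h$, two of the points $x_{k\ell}$, $0\le k\ell\le N$, are within $h/2$ of each other in $\torus$. An iterate of $g$ then maps the closed interval of radius $h$ around the first one into itself, and has a fixed point there. This is impossible. Hence $N\le3A^8=3t^{-8\kappa}$, which proves \textbf{HSW} since $\kappa$ is arbitrary.
\end{proof}

\subsection{H\"older quasi-periodic tori}

\begin{proposition}\label{tori}
If $P_*$ has a H\"older quasi-periodic graph, then \textbf{\emph{HLE}} holds, and \textbf{\emph{HSW}} holds with $\F=\{P_*\}$.
\end{proposition}

\begin{proof}
We omit the stars. The map $g$ is uniquely ergodic. Since translations are isometries, there is $\beta\in(0,1]$ such that nearby points satisfy
\begin{equation}\label{equi}
 |g^n(x)-g^n(x')|\le C|x-x'|^\beta\qquad\text{for all }n\in\integer .
\end{equation}

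\emph{The exponents.} By \eqref{pairing}, it suffices to show that the exponent $0$ has multiplicity at least $d$. Suppose that it does not. Take a Lyapunov regular point $z_0\in\Gamma$, typical for the invariant measure. Let $\Pi^s_m,\Pi^c_m,\Pi^u_m$ be the Oseledets projections at $z_m$ for the negative, zero and positive exponents, and let $\Phi(n,m)=Df^{n-m}(z_m)$. By \cite{BP07}, there is $a>0$ such that, for every $\eta>0$,
\begin{align*}
 \|\Phi(n,m)\Pi^s_m\|&\le C_\eta e^{\eta|m|-2a(n-m)}&&(n\ge m),\\
 \|\Phi(n,m)\Pi^u_m\|&\le C_\eta e^{\eta|m|-2a(m-n)}&&(n\le m),\\
 \|\Phi(n,m)\Pi^c_m\|&\le C_\eta e^{\eta|m|+\eta|n-m|}&&(n,m\in\integer).
\end{align*}
Fix $\eta=a\beta/2$.

The rank of $\Pi^c_0$ is less than $d$. By the Borsuk--Ulam theorem, the sphere of small radius $h$ around $x_0$ contains two antipodal points whose lifts $z_0',z_0''\in\Gamma$ satisfy $\Pi^c_0(z_0'-z_0'')=0$. Put $d_n=z_n'-z_n''$. By \eqref{equi}, both orbits stay within $Ch^\beta$ of $z_n$. Hence $|d_n|\le1$, and
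\[
 d_m=Df(z_{m-1})d_{m-1}+R_m,\qquad|R_m|\le Ch^\beta|d_{m-1}| .
\]
Since $d_n$ is bounded and $\Pi^c_0d_0=0$, variation of constants gives
\[
 d_n=\sum_{m\le n}\Phi(n,m)\Pi^s_mR_m-\sum_{m>n}\Phi(n,m)\Pi^u_mR_m\pm{\sum_m}'\,\Phi(n,m)\Pi^c_mR_m,
\]
where the last sum is over $\min(0,n)<m\le\max(0,n)$ and has the sign of $n$.

Let $M=\max_ne^{-a|n|}|d_n|$. Then $M\ge|d_0|\ge h$, so the maximum is attained at some $n$ with $e^{a|n|}\le1/h$. For this $n$, the formula above gives
\[
 M\le Ch^\beta e^{\eta|n|}M\le Ch^{\beta/2}M,
\]
which is false for small $h$. This proves \textbf{HLE}.

\smallskip
\emph{The windows.} Take a $t$-window. Let $A$ and $\ell$ be as in Lemma~\ref{flat}, with $\kappa<1/(10d)$, and let $k=\lfloor N/\ell\rfloor$. Let $O$ be the ball of radius $ct^{1/\beta}$ around $x_{k\ell}$. By \eqref{equi}, the orbits that reach $O$ at time $k\ell$ stay within $t$ of the window. Along almost every such orbit, Lemma~\ref{flat} gives, on each block,
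\[
 \det Dg^\ell\le Cs_1\cdots s_d\le CA^{d-1}t^{1/2}\le t^{1/4}.
\]
Therefore
\[
 ct^{d/\beta}\le\operatorname{vol}(O)=\int_{g^{-k\ell}(O)}\det Dg^{k\ell}\le t^{k/4}.
\]
For small $t$ this forces $k\le4d/\beta+1$, so that $N\le C\log(1/t)$. The bound on the products now follows from Lemma~\ref{slow}.
\end{proof}

\begin{thebibliography}{ORSS83}

\bibitem[AB16]{AB16} M.-C. Arnaud and P. Berger. The non-hyperbolicity of irrational invariant curves for twist maps and all that follows. \emph{Rev. Mat. Iberoam.} 32, 2016. arXiv:1411.7072.

\bibitem[AMB92]{AMB92} S. Aubry, R. S. MacKay and C. Baesens. Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models. \emph{Phys. D} 56, 1992.

\bibitem[BL22]{BL22} A. P. Bustamante and R. de la Llave. Gevrey estimates for asymptotic expansions of tori in weakly dissipative systems. \emph{Nonlinearity} 35, 2022.

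\bibitem[BP07]{BP07} L. Barreira and Ya. Pesin. \emph{Nonuniform hyperbolicity}. Cambridge University Press, 2007.

\bibitem[BS08]{BS08} K. Bjerkl\"ov and M. Saprykina. Universal asymptotics in hyperbolicity breakdown. \emph{Nonlinearity} 21, 2008.

\bibitem[CC10]{CC10} R. Calleja and A. Celletti. Breakdown of invariant attractors for the dissipative standard map. \emph{Chaos} 20, 2010.

\bibitem[CCL13]{CCL13} R. Calleja, A. Celletti and R. de la Llave. A KAM theory for conformally symplectic systems: efficient algorithms and their validation. \emph{J. Differential Equations} 255, 2013.

\bibitem[CCL17]{CCL17} R. Calleja, A. Celletti and R. de la Llave. Domains of analyticity and Lindstedt expansions of KAM tori in some dissipative perturbations of Hamiltonian systems. \emph{Nonlinearity} 30, 2017.

\bibitem[CF12]{CF12} R. Calleja and J.-Ll. Figueras. Collision of invariant bundles of quasi-periodic attractors in the dissipative standard map. \emph{Chaos} 22, 2012.

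\bibitem[CI99]{CI99} G. Contreras and R. Iturriaga. Convex Hamiltonians without conjugate points. \emph{Ergodic Theory Dynam. Systems} 19, 1999.

\bibitem[Fur97]{Fur97} A. Furman. On the multiplicative ergodic theorem for uniquely ergodic systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.

\bibitem[GY20]{GY20} D. Gaidashev and M. Yampolsky. Renormalization of almost commuting pairs. \emph{Invent. Math.} 221, 2020.

\bibitem[Her83]{Her83} M. R. Herman. \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol. 1}. Ast\'erisque 103--104, 1983.

\bibitem[HL06]{HL06} \`A. Haro and R. de la Llave. Manifolds on the verge of a hyperbolicity breakdown. \emph{Chaos} 16, 2006.

\bibitem[HPS77]{HPS77} M. W. Hirsch, C. C. Pugh and M. Shub. \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HSY92]{HSY92} B. R. Hunt, T. Sauer and J. A. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.} 27, 1992.

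\bibitem[Kat80]{Kat80} A. Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51, 1980.

\bibitem[KH95]{KH95} A. Katok and B. Hasselblatt. \emph{Introduction to the modern theory of dynamical systems}. Cambridge University Press, 1995.

\bibitem[KMW26]{KMW26} D. Kong, J. E. Massetti and L. Wang. Quantitative persistence and regularity of invariant graphs for dissipative twist maps. arXiv:2610.35068, 2026.

\bibitem[Ma\~n78]{Man78} R. Ma\~n\'e. Persistent manifolds are normally hyperbolic. \emph{Trans. Amer. Math. Soc.} 246, 1978.

\bibitem[Mat88]{Mat88} J. N. Mather. Destruction of invariant circles. \emph{Ergodic Theory Dynam. Systems} 8$^*$, 1988.

\bibitem[MP85]{MP85} R. S. MacKay and I. C. Percival. Converse KAM: theory and practice. \emph{Comm. Math. Phys.} 98, 1985.

\bibitem[MS17]{MS17} S. Mar\`o and A. Sorrentino. Aubry--Mather theory for conformally symplectic systems. \emph{Comm. Math. Phys.} 354, 2017.

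\bibitem[ORSS83]{ORSS83} S. Ostlund, D. Rand, J. Sethna and E. Siggia. Universal properties of the transition from quasi-periodicity to chaos in dissipative systems. \emph{Phys. D} 8, 1983.

\bibitem[OT17]{Tim17} T. Ohlson Timoudas. Power law asymptotics in the creation of strange attractors in the quasi-periodically forced quadratic family. \emph{Nonlinearity} 30, 2017.

\bibitem[Weg81]{Weg81} F. Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44, 1981.

\bibitem[YL21]{YL21} Y. Yao and R. de la Llave. Computing the invariant circle and the foliation by stable manifolds for a 2-D map by the parameterization method: numerical implementation and results. arXiv:2110.15893, 2021.

\bibitem[Yoc84]{Yoc84} J.-C. Yoccoz. Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. \emph{Ann. Sci. \'Ecole Norm. Sup.} 17, 1984.

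\bibitem[ZZ26]{ZZ26} J. Zhang and R. Zhou. The breakdown of invariant graphs for dissipative standard maps. arXiv:2611.40312, 2026.

\end{thebibliography}

\end{document}
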